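# Extensive-Form Correlated Equilibria in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Learning dynamics for *extensive-form correlated equilibrium* (EFCE) now converge at a rate close to $1/T$, but their known running times are at least quadratic in the size of the game. We give a randomized algorithm that computes an $\epsilon$-EFCE of any perfect-recall game tree with $N$ nodes in time $\widetilde O(N/\epsilon^6)$. The bound holds for every number of players, depth and branching factor, and its dependence on $N$ is optimal up to logarithmic factors. The main tool is a regret minimizer that works on the heavy paths of a decision tree, learns from sampled plays, and takes polylogarithmic amortized time per play. We combine it with a procedure that finds $\widetilde O(1/\epsilon)$ triggers that stand in for all the others. We also treat the much larger class of behavioral deviations, which may use every recommendation received so far. For this class we obtain time $N\cdot(\log N/\epsilon)^{O(1/\epsilon)}$, which is again nearly linear at every fixed accuracy.

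## 1 Introduction

Extensive-form games model interactions that unfold over time under imperfect information. Beyond the two-player zero-sum case their Nash equilibria are intractable, and the usual alternative is correlation [Aumann 1974]. In an *extensive-form correlated equilibrium* (EFCE) [von Stengel and Forges 2008], a mediator reveals each recommended action when the player has to take it, and no player profits from disobeying.

An EFCE can be found in polynomial time by the ellipsoid method [Huang and von Stengel 2008]. The search for algorithms that scale to large trees has centered on learning. Celli et al. [2020] and Farina et al. [2022] gave uncoupled dynamics with rate $T^{-1/2}$. Anagnostides et al. [2022], whose paper is our starting point, improved the rate to $T^{-3/4}$. They also singled out the cost of an iteration as a bottleneck and reduced it for the coarse version of EFCE. The rate was later improved to $\log T/T$ [Anagnostides et al. 2023].

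These rates hide polynomials in the size of the game, which is the parameter that limits applications. We therefore ask:

> *Can an approximate EFCE be computed in about the time needed to read the game tree?*

There are three obstacles.

- **A few passes over the tree are not enough.** Unless PPAD has quasi-polynomial algorithms, efficient dynamics need $2^{\log^{1-o(1)}N}$ iterations to reach even a coarse correlated equilibrium at constant accuracy [Peng and Rubinstein 2024b].
- **The state is too large.** Existing dynamics keep one continuation strategy per trigger. This takes $\Omega(N^2)$ space already for one information set with many actions, or for one long chain of binary decisions.
- **Sampling is not automatically cheap.** Learning from sampled plays can require $\Omega(N)$ plays, and a single play can have length $\Omega(N)$.

We overcome all three and answer the question positively.

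### 1.1 Contributions

Our main result uses the same notion of $\epsilon$-EFCE as the learning papers above.

**Theorem 1.1.** *There is a randomized algorithm that, given a perfect-recall game with $N$ nodes and any number of players, computes an $\epsilon$-EFCE with probability at least $1-\beta$ in time $\widetilde O(N/\epsilon^6)$. The notation hides only a fixed power of $\log(N/(\epsilon\beta))$.*

To our knowledge, no subquadratic bound was known for general trees, even at constant $\epsilon$. Linear time is necessary. Consider one player who makes a forced move and then chooses among $N-2$ leaves, one of which pays $1$ while the others pay $0$. Any $1/3$-EFCE identifies that leaf.

The standard definition bounds the gain from one trigger at a time, and a player who combines many triggers may gain more [Song et al. 2022]. Our second result covers such players. It even covers players who keep receiving recommendations after they disobey.

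**Theorem 1.2.** *In the same setting, an $\epsilon$-behavioral equilibrium can be computed with probability at least $1-\beta$ in time $N\cdot(\log(N/\beta)/\epsilon)^{O(1/\epsilon)}$.*

For combined triggers we also obtain time $\widetilde O(\Lambda^2N/\epsilon^3)$, where $\Lambda$ is at most the depth times the branching factor (Theorem 4.2).

All of these results rest on the regret minimizer of Section 3. It treats each heavy path of a decision tree as a single decision, which removes the dependence on depth. It changes its strategy in a subtree only after collecting enough samples to pay for the change. For Theorem 1.1 we add the observation that a trigger is almost dominated by any ancestor that is reached almost as often. For Theorem 1.2 we run the regret minimizer at several speeds and show that each copy competes with every behavioral deviation from the next slower copy.

### 1.2 Further Related Work

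The closest results are the sample bounds of Song et al. [2022] and Bai et al. [2022b]. With $X$ information sets and $A$ actions, they learn an EFCE from $\widetilde O(XA^2/\epsilon^2)$ and $\widetilde O(XA/\epsilon^2)$ plays respectively, times a polynomial in the depth. The first bound covers combined triggers. Both count plays rather than time, and the cost per iteration reported by Bai et al. is $O(X^2A^2)$.

Behavioral deviations are due to Morrill et al. [2021]. Their bounds for this class, and those of Song et al., are exponential in the depth. Full swap-regret minimization gives time $N^{\widetilde O(1/\epsilon)}$ [Dagan et al. 2024; Peng and Rubinstein 2024a]. Recent work obtains constant external regret in self-play [Liu et al. 2026], which concerns the dependence on $T$ rather than on $N$.

We use the following existing ideas.

- **Learning from samples.** We build on counterfactual regret and its sampled form [Zinkevich et al. 2007; Lanctot et al. 2009], balanced exploration one layer at a time [Farina et al. 2020; Bai et al. 2022a], and fixed share [Herbster and Warmuth 1998]. Postponing updates according to reach is the idea of Lazy-CFR [Zhou et al. 2020].
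- **Tree decompositions.** Heavy paths are due to Sleator and Tarjan [1983]. Maiti et al. [2025] used a related decomposition to remove path lengths from bandit external-regret bounds. Our choice of triggers resembles the quantile sketch of Shrivastava et al. [2004].
- **Reductions to external regret.** Section 4.1 follows Gordon et al. [2008], with the expected fixed points of Zhang et al. [2024]. The telescoping over time scales in Section 5 comes from Dagan et al. [2024] and Peng and Rubinstein [2024a].

## 2 Preliminaries

**Conventions.** We take $\epsilon,\beta\in(0,1/2]$. Arithmetic operations on reals, comparisons, memory accesses and draws of a uniform number in $[0,1]$ have unit cost. Our algorithms output a mixture of product distributions, stored as a time-stamped list of changes at each information set. A profile can be sampled from it within the stated time bounds. An algorithm that exceeds its time bound is stopped, and this counts as a failure.

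### 2.1 Extensive-Form Games

A game is a rooted tree with $N$ nodes. Each internal node belongs to chance or to a player, and each leaf gives every player a payoff in $[0,1]$. We assume perfect recall. Without loss of generality, chance probabilities are positive and every player moves somewhere.

Fix a player. An information set $j$ has $|j|$ nodes and action set $\mathcal A_j$. The set $\Sigma$ of *sequences* consists of $\varnothing$ and the pairs $(j,a)$ with $a\in\mathcal A_j$, and $\Sigma^*=\Sigma\setminus\{\varnothing\}$. We write $j(\sigma)$ for the information set of $\sigma$, and $\sigma_j$ for the parent sequence of $j$. The set $\Sigma_j$ contains the sequences at $j$ and its descendants, and $\preceq$ is the ancestor order. The sequence-form polytope is

$$\mathcal Q=\Big\{q\in\mathbb R_{\ge0}^{\Sigma}: q[\varnothing]=1,\ \sum_{a}q[(j,a)]=q[\sigma_j]\text{ for all }j\Big\}.$$

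We identify a strictly positive $q\in\mathcal Q$ with its behavioral strategy. The sum of $|j(\sigma)|$ over the nonempty sequences of all players counts edges of the game tree, so it is at most $N$.

### 2.2 Decision Problems and Environments

A *decision problem* is any tree of sequences and information sets as above. An *environment* specifies the law of what follows each sequence: either a child information set is presented, or the play ends with a payoff in $[0,1]$. By perfect recall, behavioral strategies of the other players induce an environment.

Let $r(j)$ be the product of the environment's transition probabilities on the way to $j$. Let $g[\sigma]$ be the corresponding product for $\sigma$, multiplied by the probability of ending right after $\sigma$ and by the mean payoff in that case. A strategy $y\in\mathcal Q$ then reaches $j$ with probability $y[\sigma_j]r(j)$ and has expected payoff $\langle g,y\rangle$.

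### 2.3 Extensive-Form Correlated Equilibrium

A mediator draws an action for every information set of every player from a joint distribution $\mu$. The *gain* of a deviation is the resulting increase in the deviator's expected payoff when everyone else obeys.

- A *trigger deviation* consists of a trigger $\tau=(j,a)\in\Sigma^*$ and a pure continuation strategy on $\Sigma_j$. The player obeys until it is at $j$ and is recommended $a$. From then on, including at $j$, it plays the continuation.
- An *$S$-deviation*, for $S\subseteq\Sigma^*$, selects any triggers from $S$, each with its own continuation. The player obeys until the first of them fires.
- A *behavioral deviation* chooses the action at each $j$ as an arbitrary function of the recommendations at $j$ and its ancestors.

The $\Sigma^*$-deviations are all the pure strategies available to a player who receives no recommendations after disobeying. Each of them is a behavioral deviation.

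**Definition 2.1.** The distribution $\mu$ is an *$\epsilon$-EFCE* if no trigger deviation of any player gains more than $\epsilon$. It is an *$\epsilon$-behavioral equilibrium* if no behavioral deviation does.

## 3 Lazy Regret Minimization on Heavy Paths

This section develops the template used in Sections 4 and 5. Omitted proofs are in Appendix A.

### 3.1 Heavy Paths and Exits

Consider a decision problem with integer weights $w(\sigma)\ge1$ on $\Sigma^*$, and $w(\varnothing)=0$. Define subtree weights and a balanced strategy $\rho$ by

$$s(\sigma)=w(\sigma)+\sum_{j:\sigma_j=\sigma}s(j),\qquad s(j)=\sum_a s((j,a)),\qquad \rho(a\mid j)=\frac{s((j,a))}{s(j)}.$$

We will run several *learners* together, each on its own decision problem. Let $W$ be an integer upper bound on the sum of their weights $s(\varnothing)$, and put $H=\lfloor\log_2W\rfloor+1$.

Link each information set to one child information set of largest weight, if it has children. The links partition the information sets into *heavy paths* $P=(j_1,\dots,j_k)$. We call $j_1$ the *top* of $P$ and write $\sigma_P$, $s(P)$, $r(P)$ for $\sigma_{j_1}$, $s(j_1)$, $r(j_1)$. We write $P'\preceq P$ if the top of $P$ lies in the subtree of the top of $P'$.

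The *layer* of $P$ is the number of paths $P'\preceq P$. The weight $s(P)$ is at most half that of the preceding path, so there are at most $H$ layers. A play meets at most one path of each layer.

An *exit* of $P$ is a sequence at an information set of $P$ other than $\sigma_{j_2},\dots,\sigma_{j_k}$. The *route* of an exit $e=(j_l,a)$ is $\{\sigma_{j_2},\dots,\sigma_{j_l},e\}$. Let $E_P$ be the set of exits and $m_P=|E_P|\le s(P)$. For every $y\in\mathcal Q$ and every sequence $\sigma$ on $P$, the constraints of $\mathcal Q$ give

$$y[\sigma]=\sum_{e\in E_P:\ \sigma\in\mathrm{route}(e)}y[e],\qquad y[\sigma_P]=\sum_{e\in E_P}y[e].\tag{1}$$

A learner keeps a positive distribution $x_P$ on each $E_P$. On entering $P$, it draws an exit from $x_P$ and follows the route while the play stays on $P$. This defines a strategy $q\in\mathcal Q$ whose behavioral probabilities on $P$ depend only on $x_P$.

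Let $V(P,e)$ be $r(P)$ times the expected payoff of a play that starts at the top of $P$, follows the route of $e$ on $P$, and follows $q$ elsewhere. Put $V(P)=\sum_ex_P(e)V(P,e)$. Both quantities lie in $[0,r(P)]$. Finally, define

$$p(P)=\frac{s(\varnothing)}{W}\cdot\frac{\rho[\sigma_P]}{H},\qquad \kappa(P)=\frac{s(P)}{p(P)}.$$

**Lemma 3.1.** *For every environment, every $y\in\mathcal Q$ and every path $P'$:*

*(a)* $\sum_Py[\sigma_P]\,r(P)\le H$.

*(b)* $\sum_{P\succeq P'}y[\sigma_P]\,\kappa(P)\le H\,y[\sigma_{P'}]\,\kappa(P')$ *and* $\sum_Py[\sigma_P]\,\kappa(P)\le H^2W$.

*(c)* $\langle g,y-q\rangle=\sum_P\sum_{e\in E_P}y[e]\,\big(V(P,e)-V(P)\big)$.

### 3.2 The Regret Minimizer

The learners share a horizon $T$, a step parameter $\delta\in(0,1]$, and an integer

$$\iota\ge\max\{5,\ \ln(3WT^2/\beta)\}.\tag{2}$$

Each learner has its own *batch parameter* $M\ge2\iota$ and sets $b_P=m_P\lceil Ms(P)/m_P\rceil$. Thus $Ms(P)\le b_P\le2Ms(P)$ and $b_P\ge2\iota m_P$.

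Initially each $x_P$ is uniform, and two vectors $G_P,C_P\in\mathbb R^{E_P}$ are zero. The environments in round $t$ may depend arbitrarily on earlier rounds. A superscript $t$ denotes a value at the start of round $t$.

**Algorithm 1 (one round).**

1. Select at most one learner, each with probability $s(\varnothing)/W$. Draw $h\in\{1,\dots,H\}$ uniformly.
2. Run one play, called a *probe*. It uses $\rho$ on layers less than $h$, the uniform exit distribution on layer $h$, and the current $x_P$ on layers greater than $h$. Let $u$ be its payoff. If it meets no path of layer $h$, end the round.
3. Let $P$ be the path of layer $h$ that was met. Draw $e$ uniformly among the exits whose route contains the last sequence played on $P$. Add $m_Pu$ to $G_P(e)$, and add $m_P$ to $C_P(e)$.
4. If $C_P(e)=b_P$, *update* every path $R\succeq P$ by setting
$$x_R(e')\leftarrow\Big(1-\frac1{2T}\Big)\frac{x_R(e')\big(1+\delta G_R(e')/b_R\big)}{1+\delta\langle x_R,G_R\rangle/b_R}+\frac1{2Tm_R}\qquad(e'\in E_R)$$
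and resetting $G_R$ and $C_R$ to zero.

The updates of $P$ divide the rounds into *batches* of $P$. A batch is *full* if it ends because a counter of $P$ itself reaches $b_P$. At most one full batch ends in each round.

**Proposition 3.2.** *With probability at least $1-\beta$, the following hold simultaneously for all learners.*

*(i) For every path $P$, exit $e\in E_P$ and interval $I$ of rounds,*
$$\sum_{t\in I}\big(V^t(P,e)-V^t(P)\big)\le3\delta\sum_{t\in I}r^t(P)+\frac{4\iota M}{\delta}\kappa(P).$$

*(ii) Every full batch $B$ of a path $P$ satisfies $\sum_{t\in B}r^t(P)\ge M\kappa(P)/4$.*

*(iii) The sum of $s(P)$ over all full batches of all paths of all learners is at most $T$.*

Step 4 takes time $O(s(P))$. This includes recomputing, in the subtree of $P$, the sequence form of $q$ and its action distributions with their prefix sums. By (iii), all updates together take time $O(T)$.

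### 3.3 Sampling Plays

To simulate a probe we only need its last sequence and its payoff. These can be sampled without walking down the tree.

**Lemma 3.3.** *Suppose that each player has a strictly positive strategy whose sequence form is stored. After $\widetilde O(N)$ preprocessing, the following operations are available.*

*(a) Record a new action distribution at $j$ in time $O(|j||\mathcal A_j|\log N)$.*

*(b) Find a player's last sequence before a given node, or the ancestor of that node in a given information set, in time $O(\log N)$.*

*(c) Sample the leaf reached from a given node $v$ in polylogarithmic time. One player may be replaced, from $v$ onward, by a strictly positive strategy $z$. For this, the sequence-form entries of $z$ must be computable in polylogarithmic time, and its action distributions must be stored with prefix sums.*

A probing strategy meets the requirements of (c). At each information set it uses one of three stored distributions. Each of its sequence-form entries is a product of at most $H$ stored factors, one for each path on the way. The draw in Step 3 is also fast, because the eligible exits form an interval when $E_P$ is ordered along $P$.

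## 4 Nearly Linear Time for EFCE

We first handle a prescribed set of triggers (Section 4.1). We then show how to choose small sets of triggers (Section 4.2) and combine the two steps (Section 4.3).

### 4.1 Dynamics for a Prescribed Set of Triggers

The *overlap* of $S\subseteq\Sigma^*$ is $\max_\sigma|\{\tau\in S:\sigma\in\Sigma_{j(\tau)}\}|$. It is at most $|S|$, and at most the player's depth times its largest number of actions. Suppose that every player has a set $S$ of overlap at most $\Lambda$, where $\Lambda\ge1$ is an integer.

The $S$-deviations are the pure strategies of a decision problem $D$, defined as follows. For $\tau\in S$, there is an information set $O_\tau$ with actions *obey* and *defect*. For $\sigma\in\Sigma$, let $o(\sigma)=(O_\tau,\text{obey})$, where $\tau$ is the last element of $S$ with $\tau\preceq\sigma$. If there is no such element, let $o(\sigma)=\varnothing$. The parent sequence of $O_\tau$ is $o(\sigma_{j(\tau)})$.

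Below $(O_\tau,\text{defect})$ hangs a copy of the subtree of $j(\tau)$. We write $(\tau;\sigma)$ for its copy of $\sigma$ and give it weight $|j(\sigma)|$. The sequences at $O_\tau$ have weight $1$. The total weight over all players is at most $W=3\Lambda N$.

The environment of $D$ is the game itself, with the player's recommendations drawn from a behavioral strategy $q$. The information set $O_\tau$ is presented when trigger $\tau$ occurs and the player has not yet defected. Until it defects, the player follows the recommendations. For a sequence-form strategy $y$ of $D$, define the linear map

$$\phi_y(q)[\sigma]=y[o(\sigma)]\,q[\sigma]+\sum_{\tau\in S:\ \sigma\in\Sigma_{j(\tau)}}q[\tau]\,y[(\tau;\sigma)].\tag{3}$$

Let $q_0$ be the uniform behavioral strategy. For an integer $L\ge1$, put

$$q_{\ell+1}=\phi_y(q_\ell),\qquad \bar q(y)=\frac1L\sum_{\ell=0}^{L-1}q_\ell.$$

We say that $O_\tau$ is *associated* with $j(\tau)$, and that a copy of $j$ is associated with $j$.

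**Lemma 4.1.** *Let $g$ be the player's payoff vector against fixed behavioral strategies of the others.*

*(a) The map $\phi_y$ sends $\mathcal Q$ to $\mathcal Q$. With recommendations from $q$, the expected payoff of $y$ in $D$ is $\langle g,\phi_y(q)\rangle$.*

*(b) The strategy $\bar q=\bar q(y)$ is strictly positive, and $\langle g,\phi_y(\bar q)-\bar q\rangle\le1/L$.*

*(c) Suppose that $y$ changes only in the subtree of an information set of $D$ associated with $j$. Then $q_0,\dots,q_{L-1}$ change only on $\Sigma_j$, and they can be recomputed in time $O(\Lambda L|\Sigma_j|)$.*

The dynamics are as follows. Every player runs one learner on its problem $D$. When the learner holds $y^t$, the player's strategy is $\bar q^t=\bar q(y^t)$. This strategy supplies the player's own recommendations and is the one faced by the others. The output $\mu$ draws $t\le T$ uniformly and then draws all recommendations independently from the strategies $\bar q^t$.

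**Theorem 4.2.** *With probability at least $1-\beta$, these dynamics compute in time $\widetilde O(\Lambda^2N/\epsilon^3)$ a distribution under which no $S$-deviation of any player gains more than $\epsilon$.*

### 4.2 Choosing the Triggers

Fix a player and a distribution $\mu$. Let $\mathrm{gain}(\sigma)$ be the largest gain of a trigger deviation with trigger $\sigma$. Let $\mathrm{mass}(\sigma)$ be the probability that obedient play passes through $\sigma$.

**Lemma 4.3.** *For $\tau\preceq\sigma$ in $\Sigma^*$,*
$$\mathrm{gain}(\sigma)\le\mathrm{mass}(\sigma),\qquad \mathrm{gain}(\sigma)\le\mathrm{gain}(\tau)+\mathrm{mass}(\tau)-\mathrm{mass}(\sigma).$$

Let $d=\lceil\log_2N\rceil$, and place the player's sequences at positions in $\{1,\dots,2^d\}$ in depth-first preorder. A sequence $\sigma$ and its descendants occupy an interval $I_\sigma$. If $\nu$ is the law of the player's last sequence under obedient play, then $\mathrm{mass}(\sigma)=\nu(I_\sigma)$.

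Consider a partition of the positions into intervals, called *cells*. Let $U(\sigma)$ be the union of the non-singleton cells that contain an endpoint of $I_\sigma$.

**Lemma 4.4.** *Given a partition into at most $K+1$ cells, one can find in time $\widetilde O(|\Sigma|+K)$ a set $S\subseteq\Sigma^*$ with $|S|\le3K+1$ and the following property. For every $\sigma\in\Sigma^*$, either $I_\sigma\subseteq U(\sigma)$, or some $\tau\in S$ satisfies $\tau\preceq\sigma$ and $I_\tau\setminus I_\sigma\subseteq U(\sigma)$.*

It would therefore suffice to have cells of small mass. However, the masses depend on the equilibrium, which depends on the cells. We resolve this by refining the cells over several runs and averaging the results.

### 4.3 Completing the Proof

**Algorithm 2.** Let $\epsilon'=\epsilon/4$ and $K=\lceil16d/\epsilon\rceil$. Each player starts with a single cell, whose counter is zero. For $k=1,\dots,K$:

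1. Compute each player's set $S$ from its cells by Lemma 4.4.
2. Run the dynamics of Theorem 4.2 with $\Lambda=3K+1$, accuracy $\epsilon'$ and failure probability $\beta'=\beta/(2K)$. Let $\mu_k$ be the output. In every round, also sample one obedient play. For each player, let $\hat\nu_k$ be the empirical law of its last sequence in these plays.
3. Add $\hat\nu_k(C)$ to the counter of each cell $C$. Replace every non-singleton cell whose counter is at least $1$ by its two halves, each with counter zero.

Output the uniform mixture of $\mu_1,\dots,\mu_K$.

*Proof of Theorem 1.1.* Each run adds a total of $1$ to a player's counters, and each split removes at least $1$. So there are never more than $K+1$ cells, and the value of $\Lambda$ is valid.

The horizon chosen in the proof of Theorem 4.2 is at least $\ln(2N/\beta')/\epsilon'^2$. By the Azuma–Hoeffding inequality and a union bound, with probability at least $1-\beta'$ we have $|\hat\nu_k(I_\sigma)-\mathrm{mass}_k(\sigma)|\le\epsilon'$ for all sequences of all players. With probability at least $1-\beta$, this estimate and Theorem 4.2 hold in all runs. Assume that they do.

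Fix a player and $\sigma\in\Sigma^*$, and let $U_k(\sigma)$ refer to the cells of run $k$. In either case of Lemma 4.4, Lemma 4.3 gives

$$\mathrm{gain}_k(\sigma)\le3\epsilon'+\hat\nu_k(U_k(\sigma)).$$

Over the whole algorithm, an endpoint of $I_\sigma$ belongs to at most $d$ non-singleton cells. Each of them collects less than $2$ during its lifetime, since its counter is below $1$ at the start of every run. Hence $\sum_k\hat\nu_k(U_k(\sigma))\le4d$. The gain of a fixed deviation is linear in the distribution, so under the output mixture

$$\mathrm{gain}(\sigma)\le\frac1K\sum_k\mathrm{gain}_k(\sigma)\le3\epsilon'+\frac{4d}{K}\le\epsilon.$$

The laws $\hat\nu_k$ of all players are computed together from the leaf counts in time $O(N)$. One counts the plays through each edge, sums over each information set to obtain $\hat\nu_k(I_\sigma)$, and subtracts the values of the child sequences. The total time is therefore $K\cdot\widetilde O(K^2N/\epsilon^3)=\widetilde O(N/\epsilon^6)$. ∎

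**Remark 4.5.** Insert a forced move before each information set, and one for each player at the root. The tree grows by a constant factor. Triggers at these moves are the deviations that define extensive-form and normal-form *coarse* correlated equilibria. The output can thus be made an $\epsilon$-equilibrium of all three kinds within the same time bound.

## 5 Nearly Linear Time for Behavioral Deviations

Behavioral deviations can have exponentially many memory states, so we do not build their decision problem. Instead, every player runs $L+1$ learners, called *levels* $0,\dots,L$, on its own decision problem. All levels use the weights $w(\sigma)=|j(\sigma)|$ and the same heavy paths. We set

$$L=\lceil3/\epsilon\rceil,\qquad W=(L+1)N,\qquad \delta=\frac{\epsilon}{9H},\qquad \Gamma=\Big\lceil\frac{60\iota H^2}{\delta\epsilon}\Big\rceil.$$

Level $\ell$ has batch parameter $M_\ell=2\iota\Gamma^{L-\ell}$, and the horizon is $T=M_0W$.

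Let $q_\ell^t$ be the strategy of level $\ell$ in round $t$, and put $\bar q^t=\frac1L\sum_{\ell<L}q^t_\ell$. All levels of a player face the environment induced by the other players' strategies $\bar q^t$. Let $g^t$ be its payoff vector.

The output $\mu$ first draws $t\le T$ uniformly. Independently for each player, it then draws $\ell\in\{0,\dots,L-1\}$ uniformly and draws that player's recommendations independently from $q_\ell^t$.

**Proposition 5.1.** *Assume the event of Proposition 3.2. Fix a player, a behavioral deviation and a level $\ell<L$. Let $y_\ell^t\in\mathcal Q$ be the strategy obtained by applying the deviation to recommendations from $q_\ell^t$. Then*
$$\sum_{t=1}^T\langle g^t,\,y_\ell^t-q_{\ell+1}^t\rangle\le\frac{2\epsilon}{3}T.$$

The comparator $y^t_\ell$ may change very often. On a given path, however, it changes only when level $\ell$ completes a full batch at that path or at an ancestor. Step 4 of Algorithm 1 ends the batches of all descendants. As a result, the probability with which the comparator plays toward a path is constant throughout each full batch of that path. This lets us charge every change to the batch that caused it.

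*Proof of Theorem 1.2.* Take $\iota=\lceil cL\ln(N/(\epsilon\beta))\rceil$. Since $\Gamma=O(\iota H^3/\epsilon^2)$ and $\ln T=\ln(2\iota W)+L\ln\Gamma$, condition (2) holds for a large absolute constant $c$. Moreover, $T=N\cdot(\log(N/\beta)/\epsilon)^{O(1/\epsilon)}$.

Given $t$, the players' levels are independent, so the deviator faces $g^t$. By Proposition 5.1, the gain of any behavioral deviation is

$$\frac1{LT}\sum_{\ell<L}\sum_t\langle g^t,y^t_\ell-q^t_\ell\rangle\le\frac{2\epsilon}3+\frac1{LT}\sum_t\langle g^t,q^t_L-q^t_0\rangle\le\frac{2\epsilon}{3}+\frac1L\le\epsilon.$$

Each probe takes polylogarithmic time by Lemma 3.3. A full batch at $P$ changes $\bar q^t$ only in the subtree of $P$. Recomputing it there and updating the sampler takes time $O((L+\log N)s(P))$. By Proposition 3.2(iii), the total time is $\widetilde O(LT)$. ∎

## 6 Conclusions

An approximate EFCE of any game tree can be computed in time nearly linear in its size and polynomial in $1/\epsilon$. At fixed accuracy, nearly linear time also suffices against all behavioral deviations. In both algorithms, a player's updates use only its own payoffs.

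Two questions remain open. The first is the best dependence on $\epsilon$ in Theorem 1.1. Our exponent is worse than that of optimistic dynamics, which remain faster when $\epsilon$ is a sufficiently small inverse polynomial in $N$. The second is whether all $\Sigma^*$-deviations can be handled in time $\widetilde O(N)\cdot\mathrm{poly}(1/\epsilon)$ on every tree. Theorem 4.2 achieves this when the overlap is polylogarithmic, while Theorem 1.2 covers every tree at a cost exponential in $1/\epsilon$.

## A Omitted Proofs

### A.1 Proofs from Section 3

**Proof of Lemma 3.1.** (a) The sum is the expected number of paths met by a play under $y$.

(b) Put $\theta(j)=y[\sigma_j]s(j)/\rho[\sigma_j]$. The definition of $\rho$ gives $s((j,a))/\rho[(j,a)]=s(j)/\rho[\sigma_j]$. Therefore

$$\sum_{j'\text{ child of }j}\theta(j')\le\sum_ay[(j,a)]\frac{s((j,a))}{\rho[(j,a)]}=\theta(j).$$

By induction, the sum of $\theta$ over any antichain in the subtree of $j$ is at most $\theta(j)$. The sum over the root information sets is $s(\varnothing)$. The tops of the paths in one layer form an antichain, and $y[\sigma_P]\kappa(P)$ equals $HW/s(\varnothing)$ times the value of $\theta$ at the top of $P$. Summing over the layers gives both claims.

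(c) Put $f(\sigma)=g[\sigma]+\sum_{R:\sigma_R=\sigma}V(R)$. A play that follows the route of $e$ leaves $P$ right after some sequence of that route, either by ending or by entering another path. Hence $V(P,e)=\sum_{\sigma\in\mathrm{route}(e)}f(\sigma)$. In the same way, $\langle g,q\rangle=f(\varnothing)$. By (1),

$$\langle g,q\rangle+\sum_P\sum_ey[e]V(P,e)=\sum_{\sigma\in\Sigma}y[\sigma]f(\sigma)=\langle g,y\rangle+\sum_P\sum_ey[e]V(P).\qquad∎$$

**Proof of Proposition 3.2.** *Concentration.* Let $X_t\in[0,m]$ be adapted, with conditional means $\xi_t$, and let $a\in(0,1]$. On a fixed interval, each of the inequalities

$$\sum X_t\le(1+a)\sum\xi_t+\frac{m\iota}a,\qquad \sum X_t\ge(1-a)\sum\xi_t-\frac{m\iota}a\tag{4}$$

fails with probability at most $\exp(-\iota)$. Indeed, $\exp(v)\le1+v+v^2$ for $|v|\le1$, so the conditional mean of $\exp(\pm aX_t/m)$ is at most $\exp((\pm a+a^2)\xi_t/m)$. Markov's inequality for the resulting supermartingale gives (4).

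Fix $P$ and drop it from $m,b,p,x,G$. Let $c^t(e)$ and $\hat g^t(e)$ be the amounts added to $C_P(e)$ and $G_P(e)$ in round $t$. Step 3 draws $e$ from its conditional law given the play. So the pair consisting of $e$ and the play has the same law as if $e$ had been drawn uniformly in advance and its route followed. The probe uses $\rho$ above $P$ and the current strategy below it. Consequently the variables

$$c^t(e),\qquad \hat g^t(e),\qquad \langle x^t,\hat g^t\rangle$$

lie in $[0,m]$ and have conditional means $p\,r^t(P)$, $p\,V^t(P,e)$ and $p\,V^t(P)$, respectively.

Apply the upper bound in (4) to the first variable with $a=1$ and to the third with $a=\delta$. Apply the lower bound to the second with $a=\delta$. There are at most $W$ exits in total and at most $T^2$ intervals. By (2), all these inequalities hold with probability at least $1-\beta$. Assume that they do.

*(i)* Within a batch, $x$ is constant and $0\le G(e)\le b$. We use $\ln(1+v)\ge(1-\delta)v$ for $v\in[0,\delta]$, together with $\ln(1+v)\le v$ and $\ln(1-\frac1{2T})\ge-\frac1T$. An update from $x$ to $x'$ then satisfies

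$$\ln x'(e)-\ln x(e)\ge\frac\delta b\big((1-\delta)G(e)-\langle x,G\rangle\big)-\frac1T.$$

At all times $x(e)\in[\frac1{2Tm},1]$, and $\ln(2Tm)\le\iota$. Sum the displayed inequality over the completed batches contained in $I$. They are consecutive, and there are at most $T$ of them. The remaining rounds of $I$ lie in at most two batches, which contribute at most $2b$ to $\sum\hat g^t(e)$. Thus

$$(1-\delta)\sum_{t\in I}\hat g^t(e)-\sum_{t\in I}\langle x^t,\hat g^t\rangle\le\frac{(\iota+3)b}{\delta}.$$

Substituting the concentration bounds and using $2m\iota\le b$ gives

$$(1-\delta)^2p\sum_{t\in I}V^t(P,e)-(1+\delta)p\sum_{t\in I}V^t(P)\le\frac{(\iota+4)b}{\delta}\le\frac{4\iota Ms(P)}{\delta}.$$

Both $V^t(P,e)$ and $V^t(P)$ lie in $[0,r^t(P)]$, and $(1-\delta)^2\ge1-2\delta$. Dividing by $p$ proves (i).

*(ii)* In a full batch $B$, some exit $e$ satisfies

$$b=\sum_{t\in B}c^t(e)\le2p\sum_{t\in B}r^t(P)+m\iota.$$

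Since $m\iota\le b/2$, we get $\sum_{t\in B}r^t(P)\ge b/(4p)\ge M\kappa(P)/4$.

*(iii)* Since $M\ge4$, part (ii) gives $s(P)\le\sum_{t\in B}p(P)r^t(P)$ for each full batch $B$ of $P$. The batches of one path are disjoint. The sum of $p(P)r^t(P)$ over all paths of all learners is the probability that round $t$ reaches Step 3, so it is at most $1$. Summing over $t$ proves (iii). ∎

**Proof of Lemma 3.3.** Number the nodes in depth-first order, so that subtrees are intervals. Let $R(v)>0$ be the probability of reaching $v$ under the stored profile.

(a) Changing the probability of one edge multiplies $R$ by a constant on an interval. A segment tree supports such multiplications, and the evaluation of $R(v)$, in time $O(\log N)$. A change at $j$ affects $|j||\mathcal A_j|$ edges. We also store prefix sums for each information set and each chance node.

(b) The subtrees below one player's edges form a laminar family of intervals. The player's last sequence before a node is constant between consecutive endpoints of these intervals, so it can be found by binary search. The lists of all players have total size $O(N)$. By perfect recall, the nodes of an information set have disjoint subtrees, so the second query is also a binary search.

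(c) Let $q$ be the stored strategy of the replaced player, and let $\sigma(v)$ be its last sequence before $v$. The probability of reaching a descendant $v'$ from $v$ is

$$\frac{R(v')}{R(v)}\cdot\frac{q[\sigma(v)]}{q[\sigma(v')]}\cdot\frac{z[\sigma(v')]}{z[\sigma(v)]}.$$

The last two factors are omitted if no player is replaced.

Decompose the game tree into heavy paths by subtree size. Along the heavy path from $v$ down to a leaf, the displayed probability is nonincreasing. Draw $U\in[0,1]$ uniformly, and use binary search to find the last node $v'$ on this path whose probability is at least $U$. This node has the law of the last node that the play visits on the path.

If $v'$ is a leaf, return it. Otherwise, use prefix sums to draw a child of $v'$ conditioned on not being the heavy child, and repeat from that child. The subtree size at least halves each time, so $O(\log^2N)$ probabilities are evaluated in total. ∎

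### A.2 Proofs from Section 4

**Proof of Lemma 4.1.** (a) Drawing recommendations from $q$ and responding with $y$ is a randomized strategy of the player. Suppose that the environment leads toward $\sigma$. The player can take all the actions of $\sigma$ in two mutually exclusive ways.

- All these actions are recommended, and the player obeys at every trigger on the way. This has probability $q[\sigma]\,y[o(\sigma)]$.
- The player defects at some $\tau$ with $\sigma\in\Sigma_{j(\tau)}$ and then plays toward $\sigma$. For each such $\tau$, this has probability $q[\tau]\,y[(\tau;\sigma)]$, and these events are disjoint.

So (3) is the sequence form of this strategy, which proves (a).

(b) We have $\bar q\ge q_0/L>0$. By linearity, $\phi_y(\bar q)-\bar q=(q_L-q_0)/L$. Expected payoffs lie in $[0,1]$, which gives the bound.

(c) Every copied sequence $(\tau;\sigma)$ in the changed subtree has $\sigma\in\Sigma_j$. If the subtree contains $o(\sigma)$, then its root is some $O_\tau$ with $\tau\preceq\sigma$, and again $\sigma\in\Sigma_j$. So the coefficients in (3) are unchanged for $\sigma\notin\Sigma_j$.

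For such $\sigma$, formula (3) reads only entries of $q$ outside $\Sigma_j$. This is because $\tau\in\Sigma_j$ implies $\Sigma_{j(\tau)}\subseteq\Sigma_j$. By induction on $\ell$, each $q_\ell$ is unchanged outside $\Sigma_j$. Each entry inside $\Sigma_j$ is a sum of at most $\Lambda+1$ terms, whose indices can be listed in advance. ∎

**Proof of Theorem 4.2.** We may assume $\Lambda\le N$. Set

$$L=\lceil3/\epsilon\rceil,\qquad \delta=\frac\epsilon{9H},\qquad M=2\iota,\qquad T=\Big\lceil\frac{12\iota MH^2W}{\delta\epsilon}\Big\rceil.$$

Condition (2) holds with $\iota=\lceil c\ln(N/(\epsilon\beta))\rceil$ for a large absolute constant $c$. Then $T=\widetilde O(\Lambda N/\epsilon^2)$. Assume the event of Proposition 3.2.

*Correctness.* Fix a player and a strategy $y$ of $D$, and let $g^t$ be the player's payoff vector in round $t$. Apply Lemma 3.1(c) in $D$, then Proposition 3.2(i) on the whole horizon, and then (1) and Lemma 3.1(a,b). By Lemma 4.1(a), the result is

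$$\sum_t\langle g^t,\phi_y(\bar q^t)-\phi_{y^t}(\bar q^t)\rangle\le3\delta HT+\frac{4\iota M}{\delta}H^2W\le\frac{2\epsilon}3T.$$

Adding the inequality of Lemma 4.1(b) for each round gives

$$\frac1T\sum_t\langle g^t,\phi_y(\bar q^t)-\bar q^t\rangle\le\frac{2\epsilon}3+\frac1L\le\epsilon.$$

When $y$ represents an $S$-deviation, the left side is its gain under $\mu$.

*Cost of a probe.* Store the strategies $\bar q^t$ in the structure of Lemma 3.3, and sample an obedient play. At most $\Lambda$ triggers of $S$ lie on it. They are found by following parent pointers in $D$ from $o(\sigma)$, where $\sigma$ is the player's last sequence. Go through them in the order of play, drawing *obey* or *defect* from the probing strategy.

If the player always obeys, return $o(\sigma)$ and the sampled payoff. If it first defects at $\tau$, find the node $v\in j(\tau)$ on the play. Sample a fresh continuation from $v$, with the player using the probing strategy of the $\tau$-copy, and return its last sequence in that copy and its payoff.

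The decision to defect at $v$ does not depend on the discarded part of the first play, and all strategies are behavioral. So the result has the law of a play of $D$. The cost is $\widetilde O(\Lambda)$.

*Cost of updates.* Consider a full batch at a path $P$ of $D$ whose top is associated with $j$. The subtree of $P$ contains a copy of $\Sigma_j$, so $s(P)\ge\sum_{\sigma\in\Sigma_j}|j(\sigma)|$. By Lemmas 4.1(c) and 3.3(a), recomputing $\bar q^t$ and updating the sampler takes time $O((\Lambda L+\log N)s(P))$. This also covers recording the changes for the output.

Initialization takes time $\widetilde O(\Lambda LN)$. By Proposition 3.2(iii), the total time is $\widetilde O(\Lambda LT)=\widetilde O(\Lambda^2N/\epsilon^3)$. ∎

**Proof of Lemma 4.3.** Couple all plays by using the same recommendations and chance moves. A trigger fires exactly when obedient play passes through it. Since payoffs lie in $[0,1]$, the first inequality follows.

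For the second, assume $\tau\ne\sigma$ and fix a continuation $\pi$ for $\sigma$. Define a continuation for $\tau$ that takes the actions leading from $j(\tau)$ to $j(\sigma)$, agrees with $\pi$ on $\Sigma_{j(\sigma)}$, and is arbitrary elsewhere.

If obedient play misses $\tau$, neither trigger fires. If it passes through $\sigma$, both deviators reach the same node of $j(\sigma)$ and then play $\pi$. The remaining event has probability $\mathrm{mass}(\tau)-\mathrm{mass}(\sigma)$, and on it the two payoffs differ by at most $1$. ∎

**Proof of Lemma 4.4.** A *boundary* is a pair of adjacent positions in different cells, so there are at most $K$ boundaries. Let $B(\sigma)$ be the set of boundaries with both positions in $I_\sigma$. The intervals $I_\sigma$ form a laminar family, and hence so do the sets $B(\sigma)$. There are therefore at most $2K$ distinct nonempty sets $B(\sigma)$.

Sequences with the same nonempty set $B(\sigma)$ have intersecting intervals, so they form a chain. From each such chain in $\Sigma^*$, put the element closest to the root into $S$. Also add every $\sigma\in\Sigma^*$ for which $I_\sigma$ is a singleton cell. Then $|S|\le3K+1$. The set is computed by locating the endpoints of each $I_\sigma$ among the cells and grouping the sequences accordingly.

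Suppose first that $B(\sigma)=\emptyset$. Then $I_\sigma$ lies within one cell. If that cell is a singleton, take $\tau=\sigma$. Otherwise $I_\sigma\subseteq U(\sigma)$.

Now suppose that $B(\sigma)\neq\emptyset$, and let $\tau\preceq\sigma$ be the selected element with $B(\tau)=B(\sigma)$. Consider a position in $I_\tau\setminus I_\sigma$. No boundary separates it from the nearer endpoint of $I_\sigma$, since such a boundary would belong to $B(\tau)\setminus B(\sigma)$. The two positions thus share a cell, which is not a singleton. Hence $I_\tau\setminus I_\sigma\subseteq U(\sigma)$. ∎

### A.3 Proof from Section 5

**Proof of Proposition 5.1.** Write $y^t=y_\ell^t$. Levels $\ell$ and $\ell+1$ have the same paths and the same values of $\kappa(P)$ and $r^t(P)$.

A behavioral deviation sees only the recommendations on the way to its current information set. So for $e\in E_P$, the entry $y^t[e]$ depends only on the level-$\ell$ distributions $x^t_{P'}$ with $P'\preceq P$. The entry $y^t[\sigma_P]$ depends only on those with $P'\prec P$.

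For each $P$, cut $\{1,\dots,T\}$ after every round in which level $\ell$ completes a full batch at some $P'\preceq P$. On each resulting piece $I$, the entries $y^t[e]$ with $e\in E_P$ are constant, and so is their sum $y^t[\sigma_P]$. Denote this sum by $y^I[\sigma_P]$.

Apply Lemma 3.1(c) to level $\ell+1$, and then Proposition 3.2(i) on each piece. Together with Lemma 3.1(a), this gives

$$\sum_t\langle g^t,y^t-q^t_{\ell+1}\rangle\le3\delta HT+\frac{4\iota M_{\ell+1}}{\delta}Z,\qquad Z=\sum_P\ \sum_{\text{pieces }I\text{ of }P}y^I[\sigma_P]\kappa(P).\tag{5}$$

By Lemma 3.1(b), the pieces starting in round $1$ contribute at most $H^2W$ to $Z$.

Every other piece starts in a round $t+1$, where round $t$ ends a unique full batch $B$ of level $\ell$, say at $P'$. The pieces starting in that round belong to the paths $P\succeq P'$.

No strict ancestor of $P'$ is updated at level $\ell$ in any round of $B$. An update before the last round would have ended the batch earlier, and in the last round only the subtree of $P'$ is updated. Therefore $y^{t+1}[\sigma_{P'}]=y^{t'}[\sigma_{P'}]$ for all $t'\in B$. Lemma 3.1(b) and Proposition 3.2(ii) now bound the contribution of these pieces:

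$$\sum_{P\succeq P'}y^{t+1}[\sigma_P]\kappa(P)\le H\,y^{t+1}[\sigma_{P'}]\kappa(P')\le\frac{4H}{M_\ell}\sum_{t'\in B}y^{t'}[\sigma_{P'}]\,r^{t'}(P').$$

Sum over all full batches of level $\ell$. The batches of one path are disjoint, so by Lemma 3.1(a) the total is at most $4H^2T/M_\ell$. Since $W=T/M_0\le T/M_\ell$, we obtain $Z\le5H^2T/M_\ell$. Substituting this into (5) and using $M_\ell=\Gamma M_{\ell+1}$ yields

$$\sum_t\langle g^t,y^t-q^t_{\ell+1}\rangle\le3\delta HT+\frac{20\iota H^2}{\delta\Gamma}T\le\frac{2\epsilon}3T.\qquad∎$$
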